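\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb Z_{\geq0}}
\newcommand{\G}{\mathcal G}
\newcommand{\pl}{\mathfrak v}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gal}{\operatorname{Gal}}
\DeclareMathOperator*{\avg}{avg}

\title{Approximation of logarithms\protect\\
by algebraic numbers of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Liu, Jiang and Zhang proved that $\log r$ has irrationality exponent $2$
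for every positive rational $r\ne1$. Equivalently, Mahler's exponent
$\omega_1(\log r)$ equals $1$. We extend the separated-weight method to
approximation by algebraic numbers of any bounded degree, with no
restriction on the fields they generate. If $r$ has height $H$, the
classical general bound for $\omega_n(\log r)$ is of order $\log H$. We
replace it by $(\log\log H)^{(n+1)/2+o(1)}$ for every fixed $n$, and by
$O(\log\log H)$ for $n=2$. The same holds for logarithms of algebraic
numbers. The proof combines an interpolation theorem for centres that
share coordinates, a determinant inequality that uses all embeddings, and
a set of centres that is almost invariant under differences of conjugates.
The conjectural value $\omega_n(\log r)=n$ is not reached for $n\geq2$.
\end{abstract}

\section{Introduction}\label{sec:introduction}
Approximation by algebraic numbers of bounded degree is the next question
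after approximation by rationals. For an algebraic target, Wirsing
\cite{wirsing71} extended Roth's theorem to approximants of degree $n$ with
exponent $2n$, and Schmidt \cite{schmidt} obtained the exponent $n+1$. The
new difficulty is that different approximants generate different fields.
A typical embedding of their compositum keeps only one approximant in $n$
close to the target.

For a transcendental number $\xi$ the question is measured by two
exponents. Let $H(P)$ be the largest modulus of a coefficient of
$P\in\Z[X]$. For an algebraic number $\beta$, let $H(\beta)$ be the height
of its minimal polynomial over $\Z$, and let $h(\beta)$ be its absolute
logarithmic Weil height. Mahler's exponent $\omega_n(\xi)$ and Koksma's
exponent $\omega_n^*(\xi)$ are the suprema of the numbers $\omega$ for which
\[
 |P(\xi)|\leq H(P)^{-\omega},\qquad\text{respectively}\qquad
 |\xi-\beta|\leq H(\beta)^{-\omega-1},
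\]
has infinitely many solutions $P$, respectively $\beta$, of degree at
most $n$. They are related by Wirsing's inequality
\cite{wirsing61,bugeaud}
\begin{equation}\label{eq:wirsing}
 \omega_n^*(\xi)\leq\omega_n(\xi)\leq\omega_n^*(\xi)+n-1.
\end{equation}
For real $\xi$ the irrationality exponent is $\mu(\xi)=\omega_1(\xi)+1$,
and the box principle gives $\omega_n(\xi)\geq n$. Equality is expected
when $\xi$ is a nonzero real logarithm of an algebraic number.

Mahler \cite{mahler} showed that these exponents are finite for a nonzero
logarithm $\lambda$ of an algebraic number $\alpha$. Following work of
Fel'dman, Cijsouw \cite{cijsouw} proved
$\omega_n(\lambda)\leq c(\lambda)n^2/(1+\log n)$. The dependence on $\lambda$
is explicit in the estimate of Nesterenko and Waldschmidt
\cite[Theorem 1]{nw}. For fixed $n$ and fixed degree of $\alpha$ it gives
\begin{equation}\label{eq:classical}
 \omega_n(\lambda)\ll A,\qquad A=1+h(\alpha)+|\lambda|,
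\end{equation}
with a saving of at most a factor of order $\log(eA/|\lambda|)$. Pad\'e
approximation gives much better bounds when $\alpha$ is very close to $1$;
see \cite{kawashima} and the graded construction in \cite{chud1}.

In 2026 OpenAI introduced a determinant with separated weights and proved
$\mu(\pi)=2$ \cite{openai}. Liu, Jiang and Zhang \cite{ljz} adapted it to
prove $\omega_1(\log r)=1$ for all positive rational $r\ne1$. The method
has since been applied to algebraic arguments \cite{chud1,chud2} and to
linear forms in several logarithms \cite{chud3,chud4}. In all these
applications the approximants lie in one number field. For $n\geq2$ we know
of no general improvement on the dependence on $\alpha$ given by \cite{nw}.

We improve that dependence exponentially, in every degree. Throughout,
$\alpha$ is a nonzero algebraic number of degree $D$ which is not a root of
unity, $\lambda$ is any complex number with $e^\lambda=\alpha$, and $A$ is as
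in \eqref{eq:classical}.

\begin{theorem}[Approximation in every degree]\label{thm:main}
Let $n\geq2$ and put $m=\max\{\lceil\log A\rceil,(3000Dn)^4\}$. Then
\[
 \omega_n(\lambda)\leq(3000Dn\log m)^n\,m^{(n+1)/2}.
\]
In particular, for every $\varepsilon>0$ and every positive rational $r\ne1$,
\[
 \omega_n(\log r)\leq c(n,\varepsilon)
 \bigl(\log\log3H(r)\bigr)^{(n+1)/2+\varepsilon}.
\]
\end{theorem}

\begin{theorem}[Quadratic approximation]\label{thm:quadratic}
We have $\omega_2(\lambda)\leq2500D\bigl(18+\log(DA)\bigr)$. In particular,
$\omega_2(\log r)\leq c\log\log3H(r)$ for every positive rational $r\ne1$,
where $c$ is an absolute constant.
\end{theorem}

The statements about $r$ follow from the general ones because
$A\leq1+2\log H(r)$. Both theorems are deduced from one inequality,
Proposition~\ref{prop:cluster}, which in degree one gives back the main
theorem of \cite{ljz}. For $n\geq2$ we do not prove the expected equality
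$\omega_n(\log r)=n$, nor any bound independent of $r$.

The weighted spaces, the passage from a curve inequality to interpolation,
and the translation of rows come from \cite{openai,ljz}, within Laurent's
method of interpolation determinants \cite{laurent}. Averaging over the
conjugates of the approximants goes back to \cite{wirsing71}. The closest
earlier idea is Chudnovsky's \cite{chud2}: he enlarges the set of centres so
that every conjugate of the \emph{argument} $\alpha$ contributes a saving.
We need a saving for the conjugates of all $m$ \emph{approximants}, which
the Galois group may move independently. This leads to sets of centres in
which many points share a coordinate. The interpolation theorems of
\cite{ljz,chud1} exclude such sets.

\paragraph{Proof outline.}
Let $\beta_1,\ldots,\beta_m$ be very good approximations to $\lambda$, of
degree at most $n$ and of rapidly increasing heights. Write
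$\beta=(\beta_1,\ldots,\beta_m)$.
\begin{enumerate}
\item \textit{Choose the centres.}
We use the points $(\alpha^j,j\beta+x)$ with $0\leq j<K$ and $x\in\Sigma$.
The finite set $\Sigma$ is almost invariant, on average over the
automorphisms $\sigma$, under translation by $\beta-\sigma^{-1}\beta$. Each
of its coordinates takes only about $m^{(n-1)/2}$ values.

\item \textit{Interpolate.}
Theorem~\ref{thm:interpolation} applies as soon as no coordinate subspace
contains too many centres. It provides a nonzero algebraic determinant.

\item \textit{Apply the product formula.}
The main cost is the height of the centres. The height of $\alpha$ enters
with a factor that is exponentially small in $m$, so $m\approx\log A$
suffices.

\item \textit{Estimate the conjugates of the determinant.}
After an automorphism fixing $\alpha$, the $K|\Sigma|$ centres lie close to
translates of the curve $(e^z,z,\ldots,z)$. On average at most $2|\Sigma|$
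translates are needed. A packing argument turns this repetition into a
saving.

\item \textit{Compare.}
The saving exceeds the cost once the exponent of approximation is larger
than about $m\cdot m^{(n-1)/2}$. For $n=2$ we do better with
$\Sigma=\{0\}$, by using the automorphisms that fix noticeably more than
half of the $\beta_i$.
\end{enumerate}

\paragraph{Organization.}
Part~\ref{part:interpolation} contains the geometry.
Part~\ref{part:proof} proves the determinant inequality and then
Theorems~\ref{thm:main} and~\ref{thm:quadratic}.
Part~\ref{part:consequences} treats powers of logarithms and describes what
remains open. Appendix~\ref{app:two} recovers exponent two, and
Appendix~\ref{app:necessity} shows that the counting conditions in the
interpolation theorem are sharp.

\part{Interpolation at sparse sets}\label{part:interpolation}
\section{Centres with shared coordinates}\label{sec:geometry}
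\paragraph{Notation.}
Let $w_0,\ldots,w_m$, $v_0$ and $\theta<1$ be positive rational numbers, and
put $v_i=w_i/\theta$ for $1\leq i\leq m$. The \emph{degree} of $Y^kX^\gamma$
is $w_0k+\sum_iw_i\gamma_i$, and $\mathcal P(T)$ is the space of polynomials
in $Y,X_1,\ldots,X_m$ of degree at most $T$. At a point
$(y,c)\in\C^*\times\C^m$, called a \emph{centre}, we use the local
coordinates $t,u_1,\ldots,u_m$ given by
\[
 Y=y(1+t),\qquad X_i=c_i+\log(1+t)+u_i.
\]
The \emph{weight} of $t^su^\kappa$ is $v_0s+\sum_iv_i\kappa_i$, and the
\emph{order} of a power series is the least weight of a monomial occurring
in it. Let $\mathcal J(T)$ be the quotient of $\C[[t,u]]$ by the series of
order at least $T$.

A statement holds for \emph{sufficiently separated} weights if it holds
whenever each $w_i$, $i\geq1$, exceeds a threshold that depends only on the
data already fixed and on $w_1,\ldots,w_{i-1}$.

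For $1\leq k\leq m$, a \emph{$k$-flat} is an affine subspace obtained by
fixing the values of $Y$ and of $m-k$ of the $X_i$. A finite set of centres
is \emph{$\theta$-sparse} if, for every $k$, each $k$-flat contains fewer
than $\theta^{-k}$ of them.

\begin{theorem}[Interpolation at sparse sets]\label{thm:interpolation}
Fix $m,N,w_0,v_0,\theta$ with $N(w_0/v_0)\theta^m<1$, and let
$w_1,\ldots,w_m$ be sufficiently separated. Let $T_0$ be a positive integer
such that all $T_0/w_i$ and $T_0/v_i$, $0\leq i\leq m$, are integers. Then,
for every $\theta$-sparse set of $N$ centres, the map
\begin{equation}\label{eq:jets}
 \mathcal P(T)\longrightarrow\mathcal J(T)^N
\end{equation}
given by expansion at the centres is onto for all large multiples $T$
of $T_0$.
\end{theorem}
Only the lower bound for $T$ depends on the centres. The sets considered in
\cite[Theorems 2 and 9]{ljz} are $\theta$-sparse, since they have at most one
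point on each $k$-flat with $k<m$ and fewer than $\theta^{-m}$ on each
$m$-flat. We follow the plan of those proofs. The change is that a curve is
now tested inside the smallest flat containing it.

\subsection{The multiplicity estimate}
The vector fields
\[
 \nabla_0=Y\partial_Y+\sum_i\partial_{X_i},\qquad
 \nabla_i=\partial_{X_i}\quad(1\leq i\leq m)
\]
commute, form a frame on $Y\ne0$, and do not increase degrees. At every
centre they equal $(1+t)\partial_t$ and $\partial_{u_i}$. Hence
$\nabla^e=\prod_i\nabla_i^{e_i}$ lowers orders by at most its \emph{cost}
$\sum_{i=0}^mv_ie_i$. Write $\partial_0=\partial_Y$ and
$\partial_i=\partial_{X_i}$.

Let $\Pi$ be either $\C^{m+1}$ or a flat on which $Y\ne0$. Let
$S\subseteq\{0,\ldots,m\}$ index the coordinates that vary on $\Pi$. On
$\Pi$ we use only the $\nabla_i$ and $\partial_i$ with $i\in S$. The
following is \cite[Lemma 3]{ljz} for this space and this frame. It compares
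the length of a transverse slice with the weighted B\'ezout bound.

\begin{lemma}[Liu, Jiang and Zhang]\label{lem:length}
Let $\epsilon_0>0$, and let $f_1,f_2,\ldots$ be finitely many polynomials on
$\Pi$ of degree at most $T$. Let $Z$ be an irreducible component of their
common zero set, of codimension $k\geq1$ in $\Pi$ and not contained in $Y=0$.
Suppose that $\nabla^ef_l$ vanishes on $Z$ for all $l$ whenever the cost of
$\nabla^e$ is less than $\epsilon_0T$. If $(\partial_i)_{i\in J}$ and
$(\nabla_i)_{i\in J'}$ are bases of the normal space of $Z$ in $\Pi$ at a
general point, then
\[
 \prod_{i\in J}w_i\leq k!\,\epsilon_0^{-k}\prod_{i\in J'}v_i.
\]
\end{lemma}

\subsection{Curves through a sparse set}
Choose a rational $\delta\in(0,1)$ such that
\begin{equation}\label{eq:delta}
 (1+3\delta)^{m+1}N(w_0/v_0)\theta^m<1,\qquad (1+3\delta)^kq\theta^k<1,
\end{equation}
the second inequality for all $1\leq k\leq m$ and all integers
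$0\leq q<\theta^{-k}$. These are finitely many conditions, and they do not
involve the centres. Put $\epsilon_0=\delta/m$. The separation we require is
\begin{equation}\label{eq:separation}
 w_i>m!\,\epsilon_0^{-m}\prod_{0\leq l<i}\frac{\max(1,v_l)}{\min(1,w_l)}
 \qquad(1\leq i\leq m).
\end{equation}

Let $\Gamma\subset\C^{m+1}$ be an irreducible curve, and let $Q$ run over the
points of its smooth projective model. Define
\[
 \deg\Gamma=\sum_Q\max\Bigl(0,-\frac{\ord_QY}{w_0},
       \max_{i}\frac{-\ord_QX_i}{w_i}\Bigr),\qquad
 e(\Gamma)=\sum_{Q\text{ over a centre}}
 \min\Bigl(\frac{\ord_Qt}{v_0},\min_i\frac{\ord_Qu_i}{v_i}\Bigr).
\]

\begin{lemma}[Curve inequality]\label{lem:curve}
If the centres are $\theta$-sparse, then
$\deg\Gamma\geq(1+\delta)e(\Gamma)$ for every $\Gamma$.
\end{lemma}
\begin{proof}
Suppose that $\deg\Gamma<(1+\delta)e(\Gamma)$. Then $\Gamma$ passes through a
centre. If $Y$ is not constant on $\Gamma$, take $\Pi=\C^{m+1}$. Otherwise
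let $\Pi$ be the smallest flat containing $\Gamma$; then no $X_i$ with
$i\in S$ is constant on $\Gamma$. In the second case, near a centre lying on
$\Pi$, the flat is given by $t=0$ and $u_i=0$ for $i\notin S$.

For large $T$ there is a nonzero polynomial $f$ on $\Pi$, of degree at most
$T$, with order at least $(1+3\delta)T$ at each centre on $\Pi$. Indeed, by
counting lattice points in simplices, the ratio of the number of conditions
to the number of coefficients tends to one of the left sides in
\eqref{eq:delta}. This is where sparsity is used.

A derivative of $f$ of cost at most $\delta T$ vanishes on $\Gamma$.
Otherwise it would restrict to a nonzero rational function with at least
$(1+2\delta)Te(\Gamma)$ zeros and at most $T\deg\Gamma$ poles.

For $0\leq l\leq m$ let $V_l\subset\Pi$ be the common zero set of the
derivatives of $f$ of cost at most $l\epsilon_0T$. Starting from $l=m$,
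choose irreducible components $Z_l$ of $V_l$ with
\[
 \Gamma\subseteq Z_m\subseteq\cdots\subseteq Z_0\ne\Pi.
\]
Their dimensions belong to $\{1,\ldots,m\}$, so $Z_l=Z_{l+1}=:Z$ for some
$l$. Lemma~\ref{lem:length} applies to $Z$ and the equations of $V_l$, and
the codimension of $Z$ is at most $m$.

Some $\partial_i$ with $i\in S$ and $i\geq1$ is not tangent to $Z$ at a
general point. For a flat this holds because $Z\ne\Pi$. For $\Pi=\C^{m+1}$,
the tangent space of $Z$ would otherwise be $\ker dY$, and $Y$ would be
constant on $\Gamma$. Let $i$ be the largest such index, and extend
$\partial_i$ to a normal basis indexed by $J$. For $l>i$ the field
$\partial_l=\nabla_l$ is tangent to $Z$ if $l\in S$, so it occurs in no normal
basis. If the $\nabla_l$ with $l\in S\setminus\{i\}$ spanned the normal
space, we could take $J'\subseteq\{0,\ldots,i-1\}$, and
Lemma~\ref{lem:length} would contradict \eqref{eq:separation}.

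Thus the hyperplane spanned by these fields contains the tangent space of
$Z$ at a general point. This hyperplane is the kernel of $dX_i-dY/Y$, so
\[
 dX_i=dY/Y\quad\text{on }Z.
\]
If $\Pi$ is a flat, $X_i$ is then constant on $Z$ and on $\Gamma$, contrary
to the choice of $\Pi$. If $\Pi=\C^{m+1}$, take a curve in $Z$, through a
general point, on which $Y$ is not constant. On its smooth projective model
$dY/Y$ has a nonzero residue and $dX_i$ has none. Both cases are impossible.
\end{proof}

\subsection{From curves to jets}
This step is the same as in \cite[Section 2.3]{ljz}. Embed $\C^{m+1}$ in
projective space by the monomials of degree at most $T_0$. Let $\mathcal X$
be the closure and $\mathcal L=\mathcal O_{\mathcal X}(1)$. The monomials
include $1$, $Y^{T_0/w_0}$ and the $X_i^{T_0/w_i}$, so the closure of an
affine curve $\Gamma$ has $\mathcal L$-degree $T_0\deg\Gamma$.

At each centre the ideal $(t^{T_0/v_0},u_1^{T_0/v_1},\ldots,u_m^{T_0/v_m})$
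has finite colength in the completed local ring. These ideals therefore
define a coherent ideal sheaf $\mathcal I$ on $\mathcal X$, trivial away from
the centres. Let $p$ be the blow-up of $\mathcal I$ and $E$ its exceptional
divisor. The strict transform of $\Gamma$ has intersection number
$T_0e(\Gamma)$ with $E$.

The class $p^*\mathcal L-(1+\delta)E$ is nef. On strict transforms of affine
curves this is Lemma~\ref{lem:curve}. Curves at infinity do not meet $E$, and
$-E$ is positive on contracted curves because it is $p$-ample. The class
$p^*\mathcal L-\delta'E$ is ample for a small rational $\delta'\in(0,1)$.
As a positive combination of these two classes, $p^*\mathcal L-E$ is ample
\cite[Corollary 1.4.10]{laz}.

For large $q$ we have $p_*\mathcal O(-qE)=\mathcal I^q$, and the higher
direct images vanish \cite[Lemma 5.4.24]{laz}. Serre vanishing on the blow-up
then gives $H^1(\mathcal X,\mathcal I^q\otimes\mathcal L^q)=0$. Hence the
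sections of $\mathcal L^q$ map onto those of
$(\mathcal O_{\mathcal X}/\mathcal I^q)\otimes\mathcal L^q$. For large $q$
every section of $\mathcal L^q$ is the restriction of a form of degree $q$,
and so is given on $\C^{m+1}$ by an element of $\mathcal P(qT_0)$. Finally,
the elements of $\mathcal I^q$ have order at least $qT_0$ at each centre.
Thus \eqref{eq:jets} is onto for $T=qT_0$, which proves
Theorem~\ref{thm:interpolation}.\qed

\part{Proof of the main theorems}\label{part:proof}
\section{Clustered centres and their parameters}\label{sec:parameters}
\subsection{The determinant inequality}
Fix positive integers $m,K,N,\eta$ and positive rational numbers
$\nu,\varepsilon,\theta$, with $\theta<1$ and
\begin{equation}\label{eq:small}
 e^\eta AKN\theta^m\leq1.
\end{equation}
Let $w_1,\ldots,w_m$ be positive integers. A \emph{configuration} consists of
a finite Galois extension $F\subset\C$ of $\Q$ containing $\alpha$, and $N$
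distinct pairs
\[
 (j_a,c_a)\in\{0,\ldots,K-1\}\times F^m\qquad(1\leq a\leq N),
\]
such that the centres $(\alpha^{j_a},c_a)$ are $\theta$-sparse and
\begin{equation}\label{eq:height}
 h(1:c_{1i}:\cdots:c_{Ni})\leq w_i\qquad(1\leq i\leq m).
\end{equation}
Put $\G=\Gal(F/\Q(\alpha))$. For $\sigma\in\G$, the \emph{offsets} of the
centres from the curve $(e^z,z,\ldots,z)$ are the complex numbers
\[
 x_{ai}=\sigma(c_{ai})-j_a\lambda.
\]
A \emph{clustering} at $\sigma$ is a set $I_\sigma\subseteq\{1,\ldots,m\}$
and a partition of $\{1,\ldots,N\}$ into $G_\sigma$ classes, such that
\begin{equation}\label{eq:close}
 |x_{ai}-x_{a'i}|\leq e^{-\nu w_i}
 \qquad\text{for $i\in I_\sigma$ and $a,a'$ in the same class}.
\end{equation}
We write $\avg$ for an arithmetic mean and $\log^+x=\max(0,\log x)$.

\begin{proposition}[Determinant inequality]\label{prop:cluster}
Let $w_1,\ldots,w_m$ be sufficiently separated, in terms of $A$ and
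$m,K,N,\eta,\nu,\varepsilon,\theta$. Then every configuration, with any choice
of clusterings, satisfies
\begin{equation}\label{eq:cluster}
 \frac1D\avg_{\sigma\in\G}\,
 \log^+\frac{\varepsilon N\theta^{m-|I_\sigma|}}{G_\sigma}
 \leq\frac{m(1-\theta)}{\nu\theta}
     +\frac{20\varepsilon m}{\eta}\log\frac{4m}{\theta}.
\end{equation}
\end{proposition}
Neither the thresholds nor the inequality involve the degree of $F$. The
proof ends in Section~\ref{subsec:comparison}.

\subsection{The weights and the radius}
Choose a rational $\rho\in(0,1)$ so close to $1$ that
\begin{equation}\label{eq:rho}
 \rho^m\geq\frac12,\qquad
 \frac m{\nu\theta}\Bigl(\frac1\rho-1\Bigr)\leq\frac\varepsilon\eta.
\end{equation}
Define
\begin{equation}\label{eq:weights}
 v_0=\frac\eta{\varepsilon\nu\theta},\qquad
 w_0=\frac{\rho v_0}{N\theta^m},\qquad R=2e^\eta AK.
\end{equation}
Then $N(w_0/v_0)\theta^m=\rho<1$. We require $w_1,\ldots,w_m$ to pass the
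thresholds of Theorem~\ref{thm:interpolation}, and also
\begin{equation}\label{eq:large-weights}
 w_i\geq2mv_0\log(8R).
\end{equation}
Now fix the weights, the configuration and the clusterings. The notation
$o(\cdot)$ refers to $T\to\infty$ through the multiples of $T_0$.

\section{An algebraic determinant and its lower bound}\label{sec:arithmetic}
In the monomial bases, the matrix of \eqref{eq:jets} has a column
$(k,\gamma)$ for each $Y^kX^\gamma$ of degree at most $T$. It has a row
$(a,s,\kappa)$ for each centre and each $t^su^\kappa$ of weight less than
$T$. The entry is zero unless $\kappa\leq\gamma$ coordinatewise, and then it
equals
\begin{equation}\label{eq:entry}
 \alpha^{j_ak}\binom\gamma\kappa\,
 [t^s]\,(1+t)^k\prod_i\bigl(c_{ai}+\log(1+t)\bigr)^{\gamma_i-\kappa_i}\in F.
\end{equation}
Let $M$ be the number of rows. For large $T$,
Theorem~\ref{thm:interpolation} lets us select $M$ columns whose determinant
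$\Delta\in F$ is nonzero.

A bar will denote the mean over all rows, or over the selected columns.
Since $\Delta\ne0$, we have $\bar\kappa_i\leq\bar\gamma_i$. Put $U=T/(m+2)$.
The volume and the barycentre of a simplex give
\begin{equation}\label{eq:rows}
 M\sim\frac{NT^{m+1}}{(m+1)!\,v_0v_1\cdots v_m},\qquad
 \bar s=\frac U{v_0}+o(T),\qquad
 \bar\kappa_i=\frac{\theta U}{w_i}+o(T).
\end{equation}
The selected columns form a proportion $\rho+o(1)$ of all columns. Bounding
a sum over them by the sum over all columns, we obtain
\begin{equation}\label{eq:columns}
 \bar\gamma_i\leq\frac U{\rho w_i}+o(T),\qquad
 \bar k\leq\frac U{\rho w_0}+o(T)\leq4N\theta^m\frac U{v_0}+o(T).
\end{equation}

To control denominators, replace $\log(1+t)$ in the $i$th factor of
\eqref{eq:entry} by
\[
 g_i(t)=\sum_{1\leq l\leq v_i/v_0}\frac{(-1)^{l+1}}lt^l.
\]
This does not change $\Delta$, as observed in \cite[Lemma 6.1]{chud1}. Indeed,
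the substitution $u_i\mapsto u_i+g_i(t)-\log(1+t)$ changes each monomial only
by terms of larger weight, so it has determinant $1$ on $\mathcal J(T)$.
We need a denominator adapted to each row.

\begin{lemma}[Row denominators]\label{lem:denominators}
There are positive integers $q_s$ with the following properties. For every
column $(k,\gamma)$ and every $\kappa\leq\gamma$, the expression
\[
 q_s\,[t^s]\,(1+t)^k\prod_i(c_i+g_i(t))^{\gamma_i-\kappa_i}
\]
is a polynomial in $c_1,\ldots,c_m$ with integer coefficients. Moreover,
\[
 \overline{\log q_s}\leq4m\frac U{v_0}\log\frac{4m}\theta+o(T).
\]
\end{lemma}
\begin{proof}
Expand the product. In a term contributing to $t^s$, the $i$th factor
supplies at most $T/w_i$ denominators $l$. Each is at most $v_i/v_0$, and
their sum is at most $s$. A prime power $p^f$ divides at most
$\min(T/w_i,s/p^f)$ of them. We may therefore take
\[
 q_s=\prod_{i=1}^m\ \prod_{p^f\leq v_i/v_0}
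       p^{\lfloor\min(T/w_i,\,s/p^f)\rfloor}.
\]
In particular $q_0=1$. For $s\geq1$, use Chebyshev's bound
$\sum_{p^f\leq x}\log p\leq2x$, partial summation, and
$\min(y,z)\leq2yz/(y+z)$. This gives
\[
 \log q_s\leq2\sum_i\int_0^{v_i/v_0}\min\Bigl(\frac T{w_i},\frac sx\Bigr)dx
 \leq4ms\log\Bigl(1+\frac T{\theta v_0s}\Bigr).
\]
The right side, extended by $0$ at $s=0$, is concave in $s$. Its mean is thus
at most its value at $\bar s$. The result follows from \eqref{eq:rows} and
$1+(m+2)/\theta\leq4m/\theta$.
\end{proof}

For a place $\pl$ of $F$, let $|\cdot|_\pl$ extend the usual real or $p$-adic
absolute value. Put
\[
 B_{i\pl}=\max(1,|c_{1i}|_\pl,\ldots,|c_{Ni}|_\pl),\qquad
 \Theta_\pl=K\bar k\log^+|\alpha|_\pl
       +\sum_i(\bar\gamma_i-\bar\kappa_i)\log B_{i\pl}.
\]
At a finite place, Lemma~\ref{lem:denominators} and the ultrametric
inequality give
\[
 \frac{\log|\Delta|_\pl}M\leq\Theta_\pl-\overline{\log|q_s|_\pl}.
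\]
Weight each place by its local degree divided by $[F:\Q]$. By
\eqref{eq:height}, the weighted sum of all the $\Theta_\pl$ is at most
$AK\bar k+\sum_i(\bar\gamma_i-\bar\kappa_i)w_i$. A weighted sum over the
archimedean places is a mean over $\sigma\in\Gal(F/\Q)$. The product formula,
together with \eqref{eq:rows} and \eqref{eq:columns}, yields
\begin{equation}\label{eq:lower}
 \avg_{\sigma\in\Gal(F/\Q)}
 \Bigl(\frac{\log|\sigma\Delta|}M-\Theta_\sigma\Bigr)
 \geq-mU\Bigl(\frac1\rho-\theta\Bigr)-AK\bar k
     -4m\frac U{v_0}\log\frac{4m}\theta-o(T).
\end{equation}

\section{Translation and bounds at the embeddings}\label{sec:analytic}
We return to the entries \eqref{eq:entry}, with the full logarithm. Put
\[
 E_{\rm an}=\bar s+R\bar k+\log(8R)\sum_i\bar\gamma_i.
\]
On $|t|=1/2$ we have $|\log(1+t)|<1$. By Cauchy's estimate, the image of an
entry under any $\sigma\in\Gal(F/\Q)$ has modulus at most
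\[
 2^{s+k}4^{|\gamma|}\max(1,|\sigma\alpha|)^{Kk}
 \prod_iB_{i\sigma}^{\gamma_i-\kappa_i},
\]
where $|\gamma|=\sum_i\gamma_i$. Since $\log M!=o(MT)$, it follows that
\begin{equation}\label{eq:trivial}
 \frac{\log|\sigma\Delta|}M\leq\Theta_\sigma+E_{\rm an}+o(T).
\end{equation}
For $\sigma\in\G$ we shall prove the stronger bound
\begin{equation}\label{eq:upper}
 \frac{\log|\sigma\Delta|}M\leq\Theta_\sigma+E_{\rm an}
 -\nu\theta U\log^+\frac{\varepsilon N\theta^{m-|I_\sigma|}}{G_\sigma}+o(T).
\end{equation}
Fix such a $\sigma$, and write $I$, $G$, $B_i$ for $I_\sigma$, $G_\sigma$,
$B_{i\sigma}$.

\subsection{Translation of each row to its cluster}
Choose one representative in each class, and let $a^*$ represent the class
of $a$. For a selected column $P=Y^kX^\gamma$, define numbers
$\Phi_{a^*,d,\chi}(P)$ by the everywhere convergent expansion
\[
 P\bigl(e^z,(z+x_{a^*i}+u_i)_i\bigr)
 =\sum_{d\geq0}\sum_{\chi\in\N^m}\Phi_{a^*,d,\chi}(P)\,(z/R)^du^\chi.
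\]
We regard $\Phi_{a^*,d,\chi}$ as a row vector. Its entry at $P$ vanishes
unless $\chi\leq\gamma$. All offsets satisfy $|x_{ai}|\leq B_i+AK\leq RB_i$,
so Cauchy's estimate on $|z|=R$ gives
\begin{equation}\label{eq:Phi}
 |\Phi_{a^*,d,\chi}(P)|\leq e^{Rk}2^{|\gamma|}
 \prod_i(2RB_i)^{\gamma_i-\chi_i}.
\end{equation}

Put $z_a(t)=j_a\lambda+\log(1+t)$. Since $\sigma$ fixes $\alpha$,
\[
 \sigma(\alpha)^{j_a}(1+t)=e^{z_a(t)},\qquad
 \sigma(c_{ai})+\log(1+t)=z_a(t)+x_{ai}.
\]
Consequently the row $(a,s,\kappa)$ of the matrix of $\sigma\Delta$ equals
\begin{equation}\label{eq:translation}
 \sum_{d\geq0}\sum_{\chi\geq\kappa}\binom\chi\kappa
 \prod_i(x_{ai}-x_{a^*i})^{\chi_i-\kappa_i}
 \Bigl([t^s]\bigl(z_a(t)/R\bigr)^d\Bigr)\,\Phi_{a^*,d,\chi}.
\end{equation}
The differences of offsets are at most $e^{-\nu w_i}$ for $i\in I$, and at
most $2RB_i$ for all $i$. On $|t|=1/2$ we have $|z_a(t)|\leq AK$, whence
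\[
 \bigl|[t^s](z_a(t)/R)^d\bigr|\leq2^s2^{-d}e^{-\eta d}.
\]

Expand $\sigma\Delta$ by multilinearity. A term is given by a choice of
$(d,\chi)$ for each row; let $\bar d$ and $\bar\chi_i$ be the means of the
chosen indices. In a nonzero term the $M$ triples $(a^*,d,\chi)$ are
distinct. Also $\chi\leq\gamma$ along some matching of rows with columns, so
\begin{equation}\label{eq:between}
 \bar\kappa_i\leq\bar\chi_i\leq\bar\gamma_i.
\end{equation}
By \eqref{eq:Phi} and the bounds just given, such a term has modulus at most
\[
 M!\,2^{-M\bar d}\exp\bigl(M(\Theta_\sigma+E_{\rm an}-\mathcal S)\bigr),
 \qquad
 \mathcal S=\eta\bar d+\nu\sum_{i\in I}w_i(\bar\chi_i-\bar\kappa_i)\geq0.
\]
Each row admits at most $(T+1)^m$ values of $\chi$, and $\sum_d2^{-d}=2$.
The expansion therefore converges absolutely, and
\begin{equation}\label{eq:saving}
 \frac{\log|\sigma\Delta|}M\leq\Theta_\sigma+E_{\rm an}-\inf\mathcal S+o(T),
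\end{equation}
the infimum being over the nonzero terms.

\subsection{Packing of distinct Taylor indices}
\begin{lemma}[Packing]\label{lem:packing}
Take $M$ points of $\N^{m+1}$, no point being taken more than $G$ times, and
let $\bar e_0,\ldots,\bar e_m$ be the means of their coordinates. Then
\[
 M\leq G\,\frac{(m+2)^{m+1}}{(m+1)!}\prod_{i=0}^m\Bigl(\bar e_i+\frac12\Bigr).
\]
\end{lemma}
\begin{proof}
Let $\phi$ be the sum of the indicator functions of the cubes
$e+[0,1)^{m+1}$ over the chosen points $e$. Then $0\leq\phi\leq G$ and
$\int\phi=M$. The linear form $\psi(x)=\sum_ix_i/(\bar e_i+\frac12)$
satisfies $\int\psi\phi=(m+1)M$. Integrating over the positive orthant, we
find
\[
 M=\int(m+2-\psi)\phi\leq G\int\max(0,m+2-\psi)
 =G\,\frac{(m+2)^{m+2}}{(m+2)!}\prod_i\Bigl(\bar e_i+\frac12\Bigr).\qedhere
\]
\end{proof}

For a nonzero term of the expansion, put
\[
 y_0=\frac{v_0(\bar d+\frac12)}U,\qquad
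 y_i=\frac{v_i(\bar\chi_i+\frac12)}U\quad(1\leq i\leq m).
\]
The estimates that follow are uniform over these terms. Apply
Lemma~\ref{lem:packing} to the points $(d,\chi)$, and use \eqref{eq:rows},
\eqref{eq:columns} and \eqref{eq:between}. This gives
\[
 y_0y_1\cdots y_m\geq(1-o(1))\frac NG,\qquad
 y_i\leq\frac1{\rho\theta}+o(1)\quad(1\leq i\leq m).
\]
By the choice of $v_0$ and the inequality $y\geq1+\log y$,
\begin{align*}
 \frac{\mathcal S}{\nu\theta U}
 &=\varepsilon y_0+\sum_{i\in I}(y_i-1)+o(1)\\
 &\geq1+\log\Bigl(\varepsilon y_0\prod_{i\in I}y_i\Bigr)-o(1)
 \geq1+\log\frac{\varepsilon N(\rho\theta)^{m-|I|}}G-o(1).
\end{align*}
As $\rho^m\geq1/2$ and $\mathcal S\geq0$, the bound \eqref{eq:saving} implies
\eqref{eq:upper}.

\subsection{Comparison of the bounds}\label{subsec:comparison}
The subgroup $\G$ has index $D$ in $\Gal(F/\Q)$. Insert \eqref{eq:upper} in
\eqref{eq:lower} for $\sigma\in\G$, and \eqref{eq:trivial} for the other
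$\sigma$. If $\Lambda$ denotes the left side of \eqref{eq:cluster}, then
\[
 \nu\theta U\Lambda\leq mU\Bigl(\frac1\rho-\theta\Bigr)+AK\bar k+E_{\rm an}
 +4m\frac U{v_0}\log\frac{4m}\theta+o(T).
\]
From \eqref{eq:small}, \eqref{eq:large-weights} and \eqref{eq:columns} we get
\[
 (AK+R)\bar k\leq12\frac U{v_0}+o(T),\qquad
 \log(8R)\sum_i\bar\gamma_i\leq\frac U{v_0}+o(T).
\]
Hence $AK\bar k+E_{\rm an}\leq14U/v_0+o(T)$. Divide by $\nu\theta U$, let $T$
tend to infinity, and use \eqref{eq:rho} and \eqref{eq:weights}:
\[
 \Lambda\leq\frac{m(1-\theta)}{\nu\theta}
 +\frac\varepsilon\eta\Bigl(15+4m\log\frac{4m}\theta\Bigr).
\]
Since $m\log(4m/\theta)>1$, Proposition~\ref{prop:cluster} follows.\qed

\section{Approximants of arbitrary degree}\label{sec:degree-n}
\subsection{The approximations and their weights}\label{subsec:select}
Let $\nu$ be rational with $0<\nu<\omega_n^*(\lambda)+1$, and let $K,C$ be
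positive integers. Give an algebraic number $\beta$ of degree at most $n$ the
weight
\[
 w(\beta)=\bigl\lceil\log\bigl((n+1)CH(\beta)\bigr)\bigr\rceil.
\]
Because the inequality for $\nu$ is strict, there are such numbers of
arbitrarily large weight with
\begin{equation}\label{eq:good}
 K|\lambda-\beta|\leq e^{-\nu w(\beta)}.
\end{equation}
We can therefore choose solutions $\beta_1,\ldots,\beta_m$ of \eqref{eq:good},
one after another, so that the weights $w_i=w(\beta_i)$ are sufficiently
separated.

The heights $h$ of the distinct conjugates of $\beta_i$ add up to the
logarithm of its Mahler measure, which is at most $\log((n+1)H(\beta_i))$.
Thus \eqref{eq:height} holds whenever every $c_{ai}$ is an integer combination
of the conjugates of $\beta_i$ in which the moduli of the coefficients have
sum at most $C$.

\subsection{An almost invariant set}
A box in $\Z^m$ is almost invariant under $(1,\ldots,1)$ only if its sides
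are at least of order $m$. The next lemma needs only sides of order
$\sqrt m$. It applies Namioka's level-set argument \cite{namioka} to the
square of a product function, as in the work of Alon and Klartag \cite{ak}.

\begin{lemma}[Almost invariant sets]\label{lem:folner}
Let $\ell\geq2$ be an integer. For $1\leq i\leq m$ let
$b_{i1},\ldots,b_{i,n-1}$ be complex numbers, and put
\[
 \Omega_i=\Bigl\{\sum_{l=1}^{n-1}z_lb_{il}:z_l\in\Z,\ |z_l|<\ell\Bigr\}.
\]
Let $(b^\sigma)$ be a nonempty finite family of vectors in
$\prod_i\{0,b_{i1},\ldots,b_{i,n-1}\}$. Then there is a nonempty set
$\Sigma\subseteq\Omega_1\times\cdots\times\Omega_m$ with
\[
 \avg_\sigma\,\bigl|(\Sigma+b^\sigma)\setminus\Sigma\bigr|
 \leq\frac{\sqrt{3m}}\ell\,|\Sigma|.
\]
\end{lemma}
No linear independence of the $b_{il}$ is assumed.
\begin{proof}
The function $f(z)=\max(0,\ell-|z|)$ on $\Z$ satisfies
\[
 \sum_zf(z)^2=\frac{\ell(2\ell^2+1)}3,\qquad
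 \sum_z\bigl(f(z)-f(z-1)\bigr)^2=2\ell.
\]
Hence the unit vector $f/\|f\|_2$ has inner product at least $1-3/(2\ell^2)$
with its translate by $1$. Let $\Psi$ be its tensor power on $\Z^{m(n-1)}$.
Let $\Psi'$ be the translate of $\Psi$ by a vector with at most $m$ entries
equal to $1$ and all other entries $0$. Then
$\langle\Psi,\Psi'\rangle\geq1-3m/(2\ell^2)$, and therefore
\[
 \|\Psi^2-\Psi'^2\|_1\leq\|\Psi-\Psi'\|_2\,\|\Psi+\Psi'\|_2
 \leq\frac{2\sqrt{3m}}\ell.
\]
Let $\varphi$ be the image of the probability measure $\Psi^2$ under the
homomorphism $(z_{il})\mapsto(\sum_lz_{il}b_{il})_i$. It is supported on
$\prod_i\Omega_i$. Each $b^\sigma$ is the image of a vector of the kind just
considered, and taking images does not increase $\ell^1$ distances. The
positive part of a difference of two probability measures carries half of
its norm, so
\[
 \sum_x\max\bigl(0,\varphi(x-b^\sigma)-\varphi(x)\bigr)
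 \leq\frac{\sqrt{3m}}\ell.
\]
Put $\Sigma_y=\{x:\varphi(x)>y\}$. The left side equals
$\int_0^\infty|(\Sigma_y+b^\sigma)\setminus\Sigma_y|\,dy$, while
$\int_0^\infty|\Sigma_y|\,dy=1$. After averaging over $\sigma$, some nonempty
$\Sigma_y$ has the required property.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $m$ be as in the theorem, and let $\nu$ be rational with
$0<\nu<\omega_n^*(\lambda)+1$. Set
\[
 K=\lceil500Dn\log m\rceil,\qquad \ell=\lceil K\sqrt{3m}\,\rceil,\qquad
 L=(2\ell)^{n-1},
\]
\[
 \theta=\frac1{27L},\qquad \eta=m,\qquad \varepsilon=\frac6K,\qquad
 C=K+2n\ell.
\]
Since $\log m\leq m^{1/4}$ and $3000Dn\leq m^{1/4}$, we have
\begin{equation}\label{eq:sizes}
 4K\leq3000Dn\log m\leq\sqrt m,\qquad
 L\leq(4K\sqrt m)^{n-1}\leq m^{n-1}.
\end{equation}
Condition \eqref{eq:small} holds for every $N\leq KL^m$, because
\[
 e^\eta AKN\theta^m\leq e^{2m}K^227^{-m}\leq(e^3/27)^m<1.
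\]
Choose $\beta_1,\ldots,\beta_m$ as in Section~\ref{subsec:select}, with
weights that pass the thresholds of Proposition~\ref{prop:cluster} for all
these finitely many values of $N$. Let $F$ be the Galois closure of
$\Q(\alpha,\beta_1,\ldots,\beta_m)$, and write
$\beta=(\beta_1,\ldots,\beta_m)$.

Let $b_{i1},\ldots,b_{i,n-1}$ be the differences $\beta_i-\beta_i'$, where
$\beta_i'$ runs over the other conjugates of $\beta_i$; complete the list with
zeros if necessary. Apply Lemma~\ref{lem:folner} to the vectors
\[
 b^\sigma=\beta-\sigma^{-1}\beta\qquad(\sigma\in\G).
\]
With the resulting set $\Sigma$, take the $N=K|\Sigma|\leq KL^m$ pairs
\[
 (j,\ j\beta+x)\qquad(0\leq j<K,\ x\in\Sigma).
\]
They satisfy \eqref{eq:height} by the choice of $C$. The value of $\alpha^j$
determines $j$, and $|\Omega_i|\leq L$. A $k$-flat therefore contains at most
$L^k<\theta^{-k}$ centres, and we have a configuration.

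For $\sigma\in\G$, the $i$th offset of the centre indexed by $(j,x)$ is
\[
 \sigma(j\beta_i+x_i)-j\lambda
 =\sigma(x_i+jb_i^\sigma)+j(\beta_i-\lambda).
\]
Put two centres in the same class when they have the same vector
$x+jb^\sigma$. By \eqref{eq:good}, this is a clustering with
$I_\sigma=\{1,\ldots,m\}$. The number of classes is
\[
 G_\sigma=\Bigl|\bigcup_{0\leq j<K}(\Sigma+jb^\sigma)\Bigr|
 \leq|\Sigma|+K\bigl|(\Sigma+b^\sigma)\setminus\Sigma\bigr|.
\]
By the choice of $\ell$, its mean is at most $2|\Sigma|$. Since
$\varepsilon N=6|\Sigma|$, Jensen's inequality shows that the left side of
\eqref{eq:cluster} is at least $(\log3)/D>1/D$.

By \eqref{eq:sizes} we have $4m/\theta\leq108m^n\leq m^{2n}$. The last term of
\eqref{eq:cluster} is thus at most $240n(\log m)/K\leq1/(2D)$.
Proposition~\ref{prop:cluster} now gives $1/(2D)\leq m/(\nu\theta)$, that is,
\[
 \nu\leq54DmL\leq54D(3000Dn\log m)^{n-1}m^{(n+1)/2}.
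\]
The same bound therefore holds for $\omega_n^*(\lambda)+1$, and
\eqref{eq:wirsing} completes the proof.\qed

\section{Quadratic approximants}\label{sec:quadratic}
We prove Theorem~\ref{thm:quadratic}. Let $\nu$ be rational with
$0<\nu<\omega_2^*(\lambda)+1$. Set $\tau=50+\lceil2\log_2(DA)\rceil$ and
\[
 m=144\tau^2,\qquad K=N=C=2^{m-\tau},\qquad
 \theta=\frac14,\qquad \eta=1,\qquad \varepsilon=2^{-\tau}.
\]
The left side of \eqref{eq:small} is $eA4^{-\tau}\leq1$. We have
$2^{\tau/2}\geq D$, and $2^{\tau/2}\geq34560\,\tau\log(48\tau)$ because
$\tau\geq50$. The last term of \eqref{eq:cluster} is therefore
\[
 5760\,\tau^22^{-\tau}\log(48\tau)\leq\frac\tau{6D}.
\]

Choose $\beta_1,\ldots,\beta_m$ as in Section~\ref{subsec:select}, with $n=2$,
and let $F$ be the Galois closure of $\Q(\alpha,\beta_1,\ldots,\beta_m)$. List
the conjugates of $\beta_i$ as $\beta_{i,0},\beta_{i,1}$, with repetition if
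$\beta_i$ is rational. Every $e\in\{0,1\}^m$ gives a configuration
\[
 \bigl(j,\ (j\beta_{1,e_1},\ldots,j\beta_{m,e_m})\bigr)\qquad(0\leq j<K),
\]
since each flat contains at most one of its centres. For $\sigma\in\G$ choose
indices $l_i(\sigma)$ with $\sigma(\beta_{i,l_i(\sigma)})=\beta_i$. By
\eqref{eq:good}, we obtain a clustering with
\[
 I_\sigma=\{i:e_i=l_i(\sigma)\},\qquad G_\sigma=1.
\]
Writing $W=2|I_\sigma|-m$, we have
$\varepsilon N\theta^{m-|I_\sigma|}=2^{W-2\tau}$.

Now average \eqref{eq:cluster} over $e$. For fixed $\sigma$, the variable $W$
is a sum of $m$ independent random signs. Its second moment is $m$ and its
fourth moment is at most $3m^2$. By H\"older's inequality the mean of $|W|$ is
at least $\sqrt{m/3}\geq6\tau$. By symmetry the mean of $\max(0,W)$ is at
least $3\tau$, so the mean of $\max(0,W-2\tau)$ is at least $\tau$. Hence
\[
 \frac{\tau\log2}D\leq\frac{3m}\nu+\frac\tau{6D},
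\]
and $\nu\leq6mD/\tau=864D\tau$. With \eqref{eq:wirsing}, this gives
\[
 \omega_2(\lambda)\leq\omega_2^*(\lambda)+1\leq864D\tau
 \leq2500D\bigl(18+\log(DA)\bigr).
\]
This proves Theorem~\ref{thm:quadratic}.\qed

\part{Consequences}\label{part:consequences}
\section{Powers and rational functions of a logarithm}\label{sec:consequences}
\begin{lemma}[Rational substitutions]\label{lem:substitution}
Let $\xi$ be transcendental and let $f\in\Q(X)$ have degree $k\geq1$. Then
$\omega_n(f(\xi))\leq\omega_{nk}(\xi)$.
\end{lemma}
\begin{proof}
Write $f=f_1/f_2$ with $f_1,f_2\in\Z[X]$ of degree at most $k$. If
$P\in\Z[X]$ is nonzero of degree at most $n$, then $f_2^nP(f_1/f_2)$ is a
nonzero integer polynomial of degree at most $nk$ and height $O(H(P))$. Its
value at $\xi$ is $f_2(\xi)^nP(f(\xi))$. Thus $|P(f(\xi))|\gg H(P)^{-\omega}$
for every $\omega>\omega_{nk}(\xi)$.
\end{proof}

\begin{corollary}[Powers of logarithms]\label{cor:powers}
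Let $r\ne1$ be a positive rational number, let $k\geq3$ and let
$\varepsilon>0$. Then
\[
 \mu\bigl((\log r)^2\bigr)\ll\log\log3H(r),\qquad
 \mu\bigl((\log r)^k\bigr)\ll_{k,\varepsilon}
 \bigl(\log\log3H(r)\bigr)^{(k+1)/2+\varepsilon}.
\]
The same bounds hold for $\mu(f(\log r))$, uniformly over all $f\in\Q(X)$ of
degree $2$ and $k$, respectively.
\end{corollary}
\begin{proof}
Take $n=1$ in Lemma~\ref{lem:substitution}, and apply
Theorems~\ref{thm:main} and~\ref{thm:quadratic}.
\end{proof}

For example, the square of $\log(q!)$ has irrationality exponent $O(\log q)$
as $q\to\infty$, whereas \eqref{eq:classical} gives $O(q\log q)$.

\section{Scope and effectivity}\label{sec:scope}
The full extension of \cite{ljz} would be $\omega_n(\log r)=n$ for all $n$.
This remains open for every $n\geq2$. Our improvement is in the dependence on
the argument, and the constants are large. For a fixed argument and
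$n\to\infty$, the bound of \cite{cijsouw} is stronger than
Theorem~\ref{thm:main}. In particular, we do not decide whether $\log2$ is an
$S$-number.

The remaining dependence on $A$ comes from \eqref{eq:small}, which forces
\[
 \frac{m(1-\theta)}\theta\geq m\log\frac1\theta\geq\log(AKN).
\]
With rational approximants, $K$ can be so large that $\log A$ is negligible
beside $\log K$. In Section~\ref{sec:degree-n} the sides of the almost
invariant set grow with $K$, so $K$ has to stay small. In
Section~\ref{sec:quadratic} the number $K$ is large, but the saving is only
of order $\sqrt m$ against a cost of order $m/\nu$.

The exponents are explicit. The height of $P$ beyond which the corresponding
lower bound for $|P(\lambda)|$ holds is not effective, because the proof
excludes only the simultaneous existence of $m$ widely separated
approximations.

\appendix
\part*{Appendices}
\section{Exponent two in degree one}\label{app:two}
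We check that Proposition~\ref{prop:cluster} contains
\cite[Theorem 1]{ljz}. Let $\alpha=r$ and $\lambda=\log r$, and let $\nu$ be
rational with $0<\nu<\omega_1^*(\lambda)+1$. Fix a rational $\theta\in(0,1)$.
For large $m$ take
\[
 K=N=C=\bigl\lfloor(eA\theta^m)^{-1/2}\bigr\rfloor,\qquad
 \eta=1,\qquad \varepsilon=m^{-2}.
\]
Choose rational $\beta_i$ as in Section~\ref{subsec:select}. The pairs
$(j,j\beta)$, $0\leq j<K$, form a configuration over $F=\Q$, with a single
class and $I=\{1,\ldots,m\}$. Inequality \eqref{eq:cluster} reads
\[
 \frac m2\log\frac1\theta-O(\log m)\leq\frac{m(1-\theta)}{\nu\theta}.
\]
Letting $m\to\infty$ and then $\theta\to1$ gives $\nu\leq2$. Hence
$\mu(\log r)=2$.

\section{Why sparsity is needed}\label{app:necessity}
Suppose that a $k$-flat contains $q$ centres and that \eqref{eq:jets} is onto
for arbitrarily large $T$. Restrict polynomials and jets to the flat, that is,
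set $t=0$ and $u_i=0$ for the fixed coordinates. The restricted map is still
onto. The ratio of the dimension of its target to that of its source tends to
$q\theta^k$, so $q\theta^k\leq1$. The same count on the whole space gives
$N(w_0/v_0)\theta^m\leq1$. For separated weights, the counting conditions of
Theorem~\ref{thm:interpolation} are therefore necessary as well as
sufficient, apart from the cases of equality.

\end{document}
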